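\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,a4wide}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{de}[thm]{Definition}

\newcommand{\B}{\mathrm{B}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ov}{ov}

\title{Infinite discrete groups without the Wiener--Pitt phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ohrysko and Wasilewski proved that the Wiener--Pitt phenomenon occurs in the Fourier--Stieltjes algebra of every discrete group with an infinite Abelian subgroup. They asked about the remaining infinite groups, in particular Tarski monsters. We show that the phenomenon can fail. For every large prime $n$ we construct a Tarski monster $G$ of exponent $n$ such that each element of $\B(G)$ is the sum of a constant and a function in $\ell^p(G)$, where $p<\infty$ is an absolute constant. Thus the Gelfand space of $\B(G)$ is the one-point compactification of $G$, and every element has a natural spectrum. In particular, there are infinite discrete groups with the Howe--Moore property.
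\end{abstract}

\maketitle

\section{Introduction}

This article decides whether the Wiener--Pitt phenomenon is a feature of all infinite discrete groups. We begin with the background of the question and the statement of the answer.

\subsection{Overview of the subject}

An element $f$ of the Fourier--Stieltjes algebra $\B(G)$ has a \textbf{natural spectrum} if $\sigma(f)=\overline{f(G)}$. We write $\NS(G)$ for the set of such elements, and we say that the \textbf{Wiener--Pitt phenomenon} occurs if $\NS(G)\neq\B(G)$. It was discovered on the real line \cite{WP} and is known to occur for all non-compact locally compact Abelian groups.

P.~Ohrysko and M.~Wasilewski \cite[Theorem 2.3]{OW} proved that it occurs for every discrete group containing an infinite Abelian subgroup. The first problem in \cite[Section 7]{OW} is whether this hypothesis can be removed. They single out Olshanskii's \textbf{Tarski monsters} \cite{Ol}, the infinite groups whose non-trivial proper subgroups all have the same prime order. Recently A.~T.~Lau and A.~\"Ulger \cite[Section 5]{LU} asked a related question: can the Gelfand space of the reduced algebra $\B_r(G)$ of an infinite discrete group be equal to $G$?

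For Lie groups the obstruction is decay of coefficients. A group has the \textbf{Howe--Moore property} \cite{HM} if the coefficients of its unitary representations without non-zero invariant vectors vanish at infinity. For connected simple Lie groups with finite centre and property (T), M.~Cowling \cite{Co} showed that these coefficients even lie in a fixed $L^p$. An infinite discrete group with the Howe--Moore property has no infinite proper subgroups \cite{CCLTV}, and to our knowledge no example was known (see also \cite{Ci}). We show that Cowling's conclusion can hold for a discrete group.

\begin{thm}\label{main}
There is an absolute constant $p<\infty$ with the following property. Let $G_0$ be an infinite torsion-free hyperbolic group with property {\normalfont (T)}. For every sufficiently large odd $n$, the group $G_0$ has an infinite quotient $G$ of exponent $n$ such that:
\begin{enumerate}[{\normalfont (i)}]
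\item all coefficients of unitary representations of $G$ without non-zero invariant vectors belong to $\ell^p(G)$;
\item $\triangle(\B(G))$ is the one-point compactification of $G$, and $\triangle(\B_0(G))=\triangle(\B_r(G))=G$;
\item $\NS(G)=\B(G)$;
\item every proper subgroup of $G$ is finite cyclic, so $G$ is a Tarski monster if $n$ is prime.
\end{enumerate}
\end{thm}

One may take for $G_0$ a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. Hence the theorem of Ohrysko and Wasilewski does not extend to all infinite discrete groups, and the question of Lau and \"Ulger has a positive answer.

The group is a limit of small cancellation quotients. We use the approach to periodic groups of T.~Delzant and M.~Gromov \cite{DG}, in the form given by R.~Coulon \cite{C1}. Relations read on randomly labelled graphs come from Gromov \cite{Gr} (see also \cite{AD}), and their effect on unitary representations was analysed by L.~Silberman \cite{Si}. Coulon and D.~Gruber \cite{CG} combined graphical relations with bounded exponent. Two other precursors are the uniformly Kazhdan groups of D.~Osin and D.~Sonkin \cite{OS}, and the work of Coulon and M.~Steenbock \cite{CS}, where a finite subset of a Burnside group is studied in an approximating group adapted to it. Our task is to impose a spectral estimate on \emph{every} finite subset, with a power saving independent of the subset.

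\subsection{Contents page}

Section \ref{basic} reduces Theorem \ref{main} to the inequality
\begin{equation}\label{decay}
\Big\|\frac1{|S|}\sum_{s\in S}\pi(s)\Big\|\le C|S|^{-\eps}
\end{equation}
for all non-empty finite $S\subset G$ and all unitary representations $\pi$ without non-zero invariant vectors. It also records a small extension of the positive result of \cite{OW}.

Section \ref{sc} describes one step of the construction. We modify the usual metric of the quotient space so that geodesics avoiding the relators are rescaled without any distortion (Lemma \ref{geod}).

Section \ref{graphs} constructs $G$. Sets in ping-pong position are treated one at a time, so a given set may have to wait for arbitrarily many steps. The absence of distortion makes the resulting estimate independent of this delay (Proposition \ref{force}).

Section \ref{dec} passes from sets in ping-pong position to arbitrary finite sets and proves \eqref{decay}. We end with remarks and open problems.

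\subsection{Definitions and Notation}

For a discrete group $G$, the algebra $\B(G)$ consists of the coefficients of unitary representations \cite{Ey}. The Fourier algebra $\mathrm{A}(G)$ is a closed ideal of $\B(G)$, it contains $\ell^2(G)$, and its Gelfand space $\triangle(\mathrm{A}(G))$ is $G$. We put $\B_0(G)=\B(G)\cap c_0(G)$. The ideal $\B_r(G)$ consists of the coefficients of representations weakly contained in the regular one. For property (T) see \cite{BHV}.

In a metric space, $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$ is the Gromov product, and $Y^{+r}$ is the closed $r$-neighbourhood of $Y$. The space is \textbf{$\delta$-hyperbolic} if $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$ for all $x,y,z,w$. A subset $Y$ is \textbf{$a$-quasi-convex} if $d(x,Y)\le(y|y')_x+a$ for all $x$ and all $y,y'\in Y$. It is \textbf{strongly quasi-convex} if it is $2\delta$-quasi-convex and its path metric exceeds $d$ by at most $8\delta$.

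A \textbf{pair} $(\Gamma,X)$ is a group acting properly and cocompactly by isometries on a proper geodesic $\delta$-hyperbolic space with a base point $o$. We write $|g|=d(o,go)$ and $\tau(g)=\lim|g^i|/i$. The symbol $O(\delta)$ denotes a quantity bounded by an absolute multiple of $\delta$. We use the following standard facts about pairs; see \cite{BH,CDP} and \cite[Section 2]{C1}.

\begin{enumerate}[(H1)]
\item The points of $[x,y]$ and $[x,z]$ at the same distance $s\le(y|z)_x$ from $x$ are at most $4\delta$ apart. Hence $z$ is within $(x|y)_z+4\delta$ of the point of $[x,y]$ at distance $(y|z)_x$ from $x$.

\item If $(x_{i-1}|x_{i+1})_{x_i}\le a$ and $d(x_i,x_{i+1})\ge b>2a+3\delta$ for all $i$, then $d(x_i,x_l)\ge(b-2a-2\delta)(l-i)$ and $(x_i|x_l)_{x_j}\le a+2\delta$ for $i\le j\le l$.

\item If $Z$ is $a$-quasi-convex and $r>a+2\delta$, then $Z^{+r}$ is strongly quasi-convex. If $Y,Y'$ are $2\delta$-quasi-convex, then for all $r\geq0$
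\[
\diam(Y^{+r}\cap Y'^{+r})\le\diam(Y^{+5\delta}\cap Y'^{+5\delta})+2r+4\delta .
\]
If moreover $u,u'\in Y$ and $(y|u')_x>(y|u)_x+\delta$, then the part of $[x,y]$ between the distances $(y|u)_x$ and $(y|u')_x$ from $x$ lies in $Y^{+7\delta}$.

\item An isometry moving $x$ and $y$ by at most $r$ moves each point of $[x,y]$ by at most $r+O(\delta)$. An isometry $g$ fixing both ends of a geodesic line moves its points by at most $\tau(g)+O(\delta)$. A finite group of isometries moves some point by $O(\delta)$.

\item An element $u\in\Gamma$ of infinite order has $\tau(u)>0$ and two fixed points at infinity. The stabiliser of this set of two points is the largest virtually cyclic subgroup containing $u$. Stabilisers of points at infinity are virtually cyclic, torsion subgroups are finite, and only finitely many conjugacy classes have $\tau$ below a given bound.
\end{enumerate}
Finite groups count as virtually cyclic.

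\section{Basic results}\label{basic}

This section contains the arguments which need no geometry. We first note that the subgroup in \cite[Theorem 2.3]{OW} may be replaced by a subquotient.

\begin{prop}\label{pos}
If a subgroup $H$ of a discrete group $G$ has an infinite Abelian quotient, then $\NS(G)\ne\B(G)$.
\end{prop}

\begin{proof}
Let $q\colon H\to Q$ be such a quotient. By the classical theorem there are $f\in\B(Q)$ and $z\in\sigma(f)$ outside $\overline{f(Q)}\cup\{0\}$. Extend $f\circ q$ by zero to $\tilde f\in\B(G)$, as in \cite{OW}. An inverse of $\tilde f-z$ would restrict to an element of $\B(H)$ constant on the cosets of $\ker q$. Such an element comes from $\B(Q)$ \cite{Ey}, so $f-z$ would be invertible. Hence $z\in\sigma(\tilde f)\setminus\overline{\tilde f(G)}$.
\end{proof}

In the opposite direction we have the following criterion.

\begin{prop}\label{crit}
Let $G$ be an infinite discrete group with property {\normalfont (T)} which satisfies \eqref{decay}. Then {\normalfont (i)--(iii)} of Theorem \ref{main} hold for every $p>1/\eps$, and all proper subgroups of $G$ are finite.
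\end{prop}

\begin{proof}
Let $f=\langle\pi(\cdot)\xi,\xi'\rangle$, where $\xi,\xi'$ are unit vectors and $\pi$ has no non-zero invariant vectors. If $\omega\in\{\pm1,\pm i\}$ and $\mathrm{Re}(\omega f)>s$ on a finite set $S$, then $s\le C|S|^{-\eps}$. So $|f|>2s$ at no more than $4(C/s)^{1/\eps}$ points, which gives (i). Splitting off the invariant vectors of a representation, we get $\B(G)=\mathbb C1\oplus\B_0(G)$ and $\B_0(G)\subset\ell^p(G)$.

Thus $f^j\in\ell^2(G)\subset\mathrm A(G)$ whenever $f\in\B_0(G)$ and $j\ge p/2$. A multiplicative functional which does not vanish on the ideal $\mathrm A(G)$ is an evaluation at a point of $G$. One which vanishes on $\mathrm A(G)$ vanishes on $\B_0(G)$, so on $\B(G)$ it is the limit at infinity. This identifies $\triangle(\B(G))$ and $\triangle(\B_0(G))$, and gives (iii). The same argument applies to $\B_r(G)$, which lies in $\B_0(G)$ because $G$ is not amenable.

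Finally, the indicator function of a subgroup belongs to $\B(G)$, so it has a limit at infinity. This is impossible for an infinite proper subgroup.
\end{proof}

The next lemma will handle sets whose elements have very different lengths.

\begin{lem}\label{hilb}
Let $W_1,\dots,W_J$ be contractions on a Hilbert space such that $\|W_iW_j^*W_l\|\le\vartheta$ whenever $i,l<j$. Then $\|\frac1J\sum_jW_j\|\le3J^{-1/2}+J^4\vartheta$.
\end{lem}

\begin{proof}
Put $\eta=1/J$, $Q_j=\sum_{i\le j}W_i^*W_i$ and $P_j=Q_j(Q_j+\eta)^{-1}=1-\eta(Q_j+\eta)^{-1}$. Define $Q_j'$ and $P_j'$ in the same way from the operators $W_iW_i^*$. Since $0=P_0\le P_1\le\dots\le P_J\le1$, we have $\sum_j\|(P_j-P_{j-1})\xi\|^2\le\|\xi\|^2$. Also
\[
\|W_j(1-P_j)\|^2\le\|(1-P_j)Q_j(1-P_j)\|\le\eta/4 .
\]
The corresponding estimates hold for $P'_j$ and $W_j^*$. By assumption,
\[
\|P'_{j-1}W_jP_{j-1}\|\le\eta^{-2}\|Q'_{j-1}W_jQ_{j-1}\|\le J^4\vartheta .
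\]
Now write
\[
W_j=W_j(1-P_j)+W_j(P_j-P_{j-1})+\big[(1-P'_j)+(P'_j-P'_{j-1})+P'_{j-1}\big]W_jP_{j-1}.
\]
For unit vectors $\xi,\xi'$ this gives
\[
|\langle W_j\xi,\xi'\rangle|\le\sqrt\eta+\|(P_j-P_{j-1})\xi\|+\|(P'_j-P'_{j-1})\xi'\|+J^4\vartheta .
\]
Average over $j$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Small cancellation quotients}\label{sc}

Here we define a class of pairs which is closed under the quotients we need. The induction is a variant of the one in \cite{DG,C1}. We give the proofs because we allow two kinds of relators and change the metric.

\subsection{Cyclic subgroups}

In the following two lemmas $(\Gamma,X)$ is a pair in which every virtually cyclic subgroup is cyclic.

\begin{lem}\label{csa}
Every $u\ne1$ lies in a unique maximal cyclic subgroup $E(u)$, and $gug^{-1}\in E(u)$ implies $g\in E(u)$.
\end{lem}

\begin{proof}
If $u$ has infinite order, use (H5). Otherwise let $E(u)$ be the normaliser of $\langle u\rangle$. An element of infinite order in it would generate with $u$ a virtually cyclic group which is not cyclic. So $E(u)$ is finite, hence cyclic. It contains every cyclic subgroup containing $u$, and it has only one subgroup of the order of $u$. Both claims follow.
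\end{proof}

\begin{lem}\label{marg}
Suppose that for any two points at distance at least $A$, the elements moving both by at most $48\delta$ generate a cyclic group. If $d(x,y)\ge A+14r$, then the set $U$ of elements moving $x$ and $y$ by at most $r$ generates a cyclic group.
\end{lem}

\begin{proof}
Let $\gamma\colon[0,L]\to X$ be a geodesic from $x$ to $y$. For $g\in U$ put $a(g)=d(x,gy)-L\in[-r,r]$. Comparing $\gamma$ and $g\gamma$ with $[x,gy]$ by (H1), we get $d(g\gamma(s),\gamma(s+a(g)))\le8\delta$ for $s\in[r,L-r]$. Hence, for $f,g,h\in U$, the elements $u=[g,h]$ and $fuf^{-1}$ move $\gamma(7r)$ and $\gamma(L-7r)$ by at most $48\delta$. They therefore generate a cyclic group. If some such $u$ is non-trivial, Lemma \ref{csa} gives $U\subset E(u)$. Otherwise the elements of $U$ commute, and $U\subset E(u)$ for any $u\in U\setminus\{1\}$.
\end{proof}

\subsection{The cone-off}

Let $(\Gamma,X)$ be a pair. Let $\cQ$ be a $\Gamma$-invariant family, with finitely many orbits, of couples $(H,Y)$, where $Y\subset X$ is closed, unbounded and strongly quasi-convex, and $H\le\Stab(Y)$ acts cocompactly on $Y$. Let $K$ be the normal subgroup generated by all the groups $H$, and put $\bar\Gamma=\Gamma/K$.

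The \textbf{cone-off} $(\dot X,\dot d)$ is obtained by attaching a hyperbolic cone of radius $\rho$ along each $Y$ \cite[Sections 4--5]{C1}. Its metric is the largest one not exceeding the given metrics on $X$ and on the cones. Each cone is a bounded length space lying within $\rho$ of its base. Two points of $Y$ at path distance $s$ are at distance $\phi(s)$ in the cone. Here $\phi$ is concave and non-decreasing, $0\le\phi(s)\le s$, and
\[
s\le F(\phi(s))\quad\text{if }\phi(s)<2\rho,\qquad\text{where }F(r):=\tfrac72\sinh(r/2).
\]
In particular $\phi(s)\ge\frac12\min\{s,1\}$ for $\rho\geq1$, and $\dot d\ge\phi\circ d$ on $X$. Let $(\bar X,\bar d)=\dot X/K$. Bars will denote images in $\bar X$ and $\bar\Gamma$.

We use the following small cancellation theorem. See \cite[Sections 1.2 and 6, Propositions 3.15 and 6.7]{C1}, or the summary in \cite[Theorem 4.8]{C2}.

\begin{thm}[Delzant--Gromov, Coulon]\label{sct}
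There are absolute constants $\delta_0,\delta_1,\Delta_0,\rho_0>0$ with the following property. Suppose that $\Gamma$ is not virtually cyclic, $\rho\ge\rho_0$ and $\delta\le\delta_0$. Suppose also that $\diam(Y^{+5\delta}\cap Y'^{+5\delta})\le\Delta_0$ for distinct members of $\cQ$, and that the non-trivial elements of each $H$ move all points of $X$ by at least $40\sinh\rho$. Then $\bar X$ is proper, geodesic and $\delta_1$-hyperbolic, and $\bar\Gamma$ acts on it properly and cocompactly. Moreover,
\begin{equation}\label{inj}
\dot d(x,gx)\ge\rho/5\qquad(x\in X,\ g\in K\setminus\{1\}).
\end{equation}
\end{thm}

We now fix some absolute constants. Only the order of the choices is important.

Choose $\delta\ge\max\{1,\delta_1\}$ so that every geodesic space $2$-bi-Lipschitz to a geodesic $\delta_1$-hyperbolic space is $\delta$-hyperbolic. Let $c$ be a multiple of $\delta$ exceeding $\delta$ and the finitely many quantities written as $O(\delta)$ below. Put
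\[
A=4c+2+28F(3c),\qquad R=10^4A,\qquad\theta_0=10^6F(4R),\qquad\theta=10^3\theta_0 .
\]
Call a $1$-Lipschitz path $\gamma$ in a geodesic $\delta$-hyperbolic space \textbf{taut} if $d(\gamma(s),\gamma(s'))\ge|s-s'|/2\theta$ whenever $|s-s'|\le L_0$. By stability of local quasi-geodesics \cite[Chapter 3]{CDP}, we can choose $L_0$, $M_0$ and $\kappa_0\in(0,1]$ with two properties. First, every taut path satisfies $d(\gamma(s),\gamma(s'))\ge\kappa_0|s-s'|$ for all $s,s'$. Second, two taut paths with the same endpoints are at Hausdorff distance at most $M_0$. Put
\begin{gather*}
\kappa=\kappa_0/8,\qquad M=2\theta_0+2M_0,\qquad\Lambda=(A+700M)/\kappa+1,\qquad r_0=25M+7\Lambda/\kappa,\\
\Lambda'=(A+14r_0)/\kappa+1,\qquad\Delta=10M+3\Lambda+3\Lambda',\\
\rho=\rho_0+10^3\big(\theta+L_0+(M_0+1)/\kappa_0\big).
\end{gather*}
Finally, choose $\lambda>0$ with $\lambda\delta\le\delta_0$, $\lambda\Delta\le\Delta_0$, $3\lambda\rho\le1$ and $100\lambda\Delta\le\kappa$. Put $T=40\lambda^{-1}\sinh\rho$.

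\begin{de}
Let $n$ be odd. A pair $(\Gamma,X)$, with the above $\delta$, is \textbf{admissible} if:
\begin{enumerate}
\item[(A1)] every virtually cyclic subgroup is infinite cyclic or cyclic of order dividing $n$;
\item[(A2)] if $d(x,y)\ge A+14r$, the elements moving $x$ and $y$ by at most $r$ generate a cyclic group;
\item[(A3)] $X=(\Gamma o)^{+3\rho}$, and if $d(x,\Gamma o)>r+1$, at most $n$ elements move $x$ by at most $2r$.
\end{enumerate}
A family $\cQ$ as above, possibly empty, is a \textbf{relator family} if:
\begin{enumerate}
\item[(Q1)] $\diam(Y^{+5\delta}\cap Y'^{+5\delta})\le\Delta$ for distinct members of $\cQ$;
\item[(Q2)] the non-trivial elements of each $H$ move all points by at least $T$;
\item[(Q3)] each $\Stab(Y)$ is torsion-free, and it either equals $H$ or is cyclic and contains $H$ with index $n$.
\end{enumerate}
\end{de}

\subsection{The induction step}

Let $(\Gamma,X)$ be admissible, with $\Gamma$ not cyclic, and let $\cQ$ be a relator family. Theorem \ref{sct} applies to the rescaled space $(X,\lambda d)$. From now on $\dot X$ and $\bar X$ are built from this rescaled space, while $d$ remains the original metric.

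Let $\ddot d$ be the metric on $\dot X$ defined like $\dot d$, but with the metrics of the cones \emph{doubled}. It is an invariant length metric, $\dot d\le\ddot d\le2\dot d$, and $\ddot d\le\lambda d$ on $X$. The quotient metric $d'$ on $\bar X$ satisfies $\bar d\le d'\le2\bar d$. So $X':=(\bar X,d')$ is a proper length space, hence geodesic, and it is $\delta$-hyperbolic. We call $(\bar\Gamma,X')$, with base point $\bar o$, the \textbf{quotient pair}.

Two observations will be used repeatedly.

\emph{Lifting.} Let $x\in X$. By \eqref{inj}, the open $\dot d$-ball of radius $\rho/20$ about $x$ maps isometrically onto the corresponding $\bar d$-ball. If $\bar g$ moves $\bar x$ by at most $r\le\rho/100$, it has a unique lift $g$ with $\dot d(x,gx)<\rho/20$, which we call its \textbf{short lift}. It satisfies
\begin{equation}\label{lift}
d(x,gx)\le F(r)/\lambda ,
\end{equation}
and $\dot d(z,gz)=\bar d(\bar z,\bar g\bar z)$ whenever $\dot d(x,z)\le\rho/100$. By uniqueness, short lifts respect products as long as the factors and the product move $\bar x$ by at most $\rho/100$.

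\emph{Depth.} The \textbf{depth} of $z\in\dot X$, and of $\bar z$, is $\dot d(z,X)$. An element moving $z$ by less than twice its depth stabilises the cone containing $z$. By (Q3), the elements of $\bar\Gamma$ moving $\bar z$ by less than twice its depth therefore lie in a cyclic group of order dividing $n$. The same holds for $\ddot d$ and $d'$.

\begin{prop}\label{step}
The quotient pair is admissible. If $\bar g\in\bar\Gamma$ has infinite order, then $\tau(\bar g)\ge1$, or $\tau(\bar g)\ge\lambda^2\tau(g)$ for some lift $g$.
\end{prop}

\begin{proof}
The image of $X$ lies within $d'$-distance $3\lambda\rho\le1$ of the orbit of $\bar o$, and $X'$ lies within $2\rho$ of that image. With the observation on depth, this gives (A3). In the rest of the proof distances are measured by $\bar d$ and $\dot d$ unless stated otherwise.

We turn to (A1). A finite subgroup of $\bar\Gamma$ moves some point by $O(\delta)\le c$. If that point has depth at least $c$, the subgroup is cyclic of order dividing $n$. Otherwise the subgroup moves a point $\bar x$ with $x\in X$ by at most $3c$. Its short lifts then form an isomorphic subgroup of $\Gamma$, and the same conclusion holds.

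In particular $\bar\Gamma$ has no involutions. So an infinite virtually cyclic subgroup has a finite normal subgroup $\bar P$ with quotient $\mathbb Z$. Suppose $\bar P\ne1$. By (H4), $\bar P$ moves all points of some geodesic line $\gamma$ by $O(\delta)\le c$. Cones are bounded, so we may assume that $\gamma(0)=\bar x_0$ with $x_0\in X$. Let $P$ be the group of short lifts of $\bar P$ at $x_0$.

We construct points $x_i\in X$, moved by $P$ by at most $3c$, with $\bar d(\bar x_i,\gamma(i))\le c$. Given $x_i$, lift $\gamma(i+1)$ to a point $z$ within $c+1$ of $x_i$. Then $P$ moves $z$ by at most $c$. The groups $\Stab(Y)$ are torsion-free, so $z$ has depth less than $c$, and we choose $x_{i+1}\in X$ within $c$ of $z$. Thus $P$ moves the points of an unbounded subset of $(X,d)$ by a bounded amount. By properness and cocompactness its centraliser is infinite, contrary to Lemma \ref{csa}. This proves (A1).

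For (A2) we check the hypothesis of Lemma \ref{marg}. Suppose that a set $U\subset\bar\Gamma$ moves two points at $d'$-distance at least $A$ by at most $48\delta$. By (H4), it moves two points at $\bar d$-distance exactly $A/2$ by $O(\delta)\le c$. If one of them has depth at least $c$, then $\langle U\rangle$ is cyclic. Otherwise there are $x,y\in X$ with $|\dot d(x,y)-A/2|\le2c$ such that $U$ moves $\bar x$ and $\bar y$ by at most $3c$. The short lifts at $x$ move $x$ and $y$ by at most $F(3c)/\lambda$ in the metric $d$, while
\[
d(x,y)\ge(A/2-2c)/\lambda\ge A+14F(3c)/\lambda .
\]
By (A2) for $\Gamma$ they generate a cyclic group, and so does $U$.

Finally, let $\bar\tau\le\tau(\bar g)$ be the stable translation length of $\bar g$ for $\bar d$. We may assume $\bar\tau<1$. Put $J=\lfloor1/\bar\tau\rfloor$. A line joining the fixed points of $\bar g$ contains a point $\bar x$ with $x\in X$, and $\bar g,\dots,\bar g^J$ move it by $O(\delta)\le c$. If $g$ is the short lift of $\bar g$, then $g^J$ is the short lift of $\bar g^J$. By \eqref{lift}, $J\tau(g)\le F(c)/\lambda$. Hence $\bar\tau\ge1/2J\ge\lambda^2\tau(g)$.
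\end{proof}

For $x,y\in X$ define the \textbf{overlap}
\[
\ov(x,y)=\sup\{|(y|u)_x-(y|u')_x|:(H,Y)\in\cQ,\ u,u'\in Y\},
\]
with value $0$ if $\cQ$ is empty. The last part of the next lemma is the reason for doubling the cones.

\begin{lem}\label{geod}
Suppose that $\ov(x,y)\le\theta/\lambda$.
\begin{enumerate}[{\normalfont (i)}]
\item We have $d'(\bar x,\bar y)\ge\kappa_0\lambda d(x,y)$, and the image of $[x,y]$ lies within $d'$-distance $2M_0$ of any geodesic of $X'$ from $\bar x$ to $\bar y$.
\item If $\ov(x,y')\le\theta/\lambda$ and $\bar y'=\bar y$, then $y'=y$.
\item If $\ov(x,y)\le1/\lambda$, then $d'(\bar x,\bar y)=\lambda d(x,y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ parametrise $[x,y]$ by $\lambda d$-arclength, and put $\psi(u)=\lambda(y|u)_x$. Then $\psi(\gamma(s))=s$, and $\psi$ is $1$-Lipschitz for $\lambda d$. Suppose $\lambda\ov(x,y)\le\vartheta$, where $\vartheta\ge1$. If $u,u'\in Y$ are at rescaled path distance $s$, then
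\[
|\psi(u)-\psi(u')|\le\min\{s,\vartheta\}\le2\vartheta\phi(s).
\]
So on $X$ the function $\psi$ is $2\vartheta$-Lipschitz for $\dot d$ and $\vartheta$-Lipschitz for $\ddot d$. Taking $\vartheta=\theta$ and using the local isometry, we see that $\bar\gamma$ is taut in $(\bar X,\bar d)$. Geodesics of $X'$ are also taut, and (i) follows.

Now take any taut path from $\bar x$ to $\bar y$. Choose points $\bar z_0=\bar x,\dots,\bar z_q=\bar y$ on it whose consecutive parameters differ by at most $1$. Choose $s_i$ with $\bar d(\bar z_i,\bar\gamma(s_i))\le M_0$, taking the endpoints of $\gamma$ for $i=0,q$. Let $z_i$ be the lift of $\bar z_i$ within $M_0$ of $\gamma(s_i)$, so that $z_0=x$ and $z_q=y$. Since $|s_{i+1}-s_i|\le(2M_0+1)/\kappa_0$, both $z_i$ and $z_{i+1}$ lie within $\rho/100$ of $\gamma(s_i)$. By \eqref{inj}, $\dot d(z_i,z_{i+1})\le1$, and all other lifts of $\bar z_{i+1}$ are at distance at least $\rho/10$ from $z_i$.

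Apply this to the image of $[x,y']$. By induction the points $z_i$ are the corresponding points of $[x,y']$, which gives (ii).

Apply it instead to a geodesic of $X'$. Then $\ddot d(z_i,z_{i+1})=d'(\bar z_i,\bar z_{i+1})$, so $\ddot d(x,y)\le d'(\bar x,\bar y)$. In case (iii) we may take $\vartheta=1$, which gives $\lambda d(x,y)\le\ddot d(x,y)$. The inequality $d'(\bar x,\bar y)\le\lambda d(x,y)$ always holds.
\end{proof}

\section{Relations read on graphs}\label{graphs}

We now iterate Proposition \ref{step}. Most steps impose the exponent $n$. Each of the other steps imposes one spectral inequality.

\subsection{Towers}

Let $G_0$ be as in Theorem \ref{main}, with a fixed finite generating set. It satisfies (A1). Its Cayley graph satisfies the hypothesis of Lemma \ref{marg}, with its own hyperbolicity constant and some constant in place of $A$. Indeed, otherwise compactness would give a finite set which generates a non-cyclic group and fixes a point at infinity. Shrinking the Cayley graph, we obtain an admissible pair $(G_0,X_0)$ in which the generators have length at most $1/4$.

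Let $0<\tau_0\le\lambda^4$ be a lower bound for $\tau$ on $G_0\setminus\{1\}$, and fix an odd $n\ge T/\tau_0$. From now on $C$ denotes constants depending only on $(G_0,X_0)$ and $n$, and $\eps\in(0,1)$ denotes absolute constants. Both may change from line to line.

Consider an admissible pair in which $\tau\ge\tau_0$ on elements of infinite order. For each maximal infinite cyclic subgroup $\langle g\rangle$ with $\tau(g)\le1$, the union of the lines joining the fixed points of $g$ is $O(\delta)$-quasi-convex. By (H3), its closed neighbourhood $Y_g$ of a fixed radius $O(\delta)$ is strongly quasi-convex, and $\Stab(Y_g)=\langle g\rangle$. The couples $(\langle g^n\rangle,Y_g)$ form a relator family. Indeed, (Q2) holds because $n\tau_0\ge T$. Also, $g$ moves the points of $Y_g^{+5\delta}$ by $O(\delta)\le c$, so (Q1) follows from (A2) and $A+14c\le\Delta$.

We call the passage to this quotient a \textbf{periodic step}. After it, every element which had $\tau\le1$ has order dividing $n$. By Proposition \ref{step}, the elements of infinite order then satisfy $\tau\ge\lambda^2$.

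A \textbf{tower} is a sequence $(G_0,X_0),(G_1,X_1),\dots$ in which $(G_{j+1},X_{j+1})$ is the quotient of $(G_j,X_j)$ by a relator family $\cQ_j$, and every step is periodic or immediately follows a periodic step. We write $d_j$ and $|\cdot|_j$ for the metric and the length at level $j$. We use the same letter for an element or a point and its images at later levels.

We have $|g|_{j+1}\le\lambda|g|_j$. By \eqref{inj}, a non-trivial commutator of two generators survives at all levels, so no $G_j$ is cyclic. By Proposition \ref{step}, all the pairs are admissible and satisfy $\tau\ge\tau_0$ on elements of infinite order. Since $1+2T/\tau_0\le3n$, we obtain the following bound at every level.

\begin{enumerate}
\item[(N)] A cyclic subgroup has at most $3n$ elements moving a given point by at most $T$. Hence, if $r\le T$ and $d_j(x,y)\ge A+14r$, at most $3n$ elements move both $x$ and $y$ by at most $r$.
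\end{enumerate}

\subsection{Good words}

\begin{de}
A finite set $S\subset G_k$ is \textbf{$k$-separated} if there is $t\in[R,\theta_0/\lambda]$ such that $t/2\le|s|_k\le2t$ for all $s\in S$, and
\[
(so|s'o)_o\le t/10,\qquad(s^{-1}o|s'^{-1}o)_o\le t/10\qquad\text{for all distinct }s,s'\in S.
\]
\end{de}

Fix such a set, with $N$ elements. A \textbf{word} will always be an alternating word $s_1^{\pm1}s_2^{\mp1}s_3^{\pm1}\cdots$ over $S$. Its \textbf{type} is the first exponent, and it is \textbf{reduced} if $s_i\ne s_{i+1}$ for all $i$. Its \textbf{vertices} $x_0=o,x_1,\dots$ are the images of $o$ under its prefixes.

Put $\kappa_k=1/8$ and $M_k=2t$, and for $j>k$ put $\kappa_j=\kappa$ and $M_j=M$. (When $k=0$ these symbols should not be confused with the stability constants, which enter below only through Lemma \ref{geod} and the constants $\kappa$ and $M$.) For $j\ge k$ let
\[
\sigma_j=2t\lambda^{j-k}\le M_j,\qquad\ell_j=\Big\lceil\frac{\Delta+10M_j}{\kappa_j\sigma_j}\Big\rceil .
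\]
The choice of constants gives
\begin{equation}\label{sizes}
5\sigma_k\ell_k\le40\Delta+810t\le\theta/\lambda,\qquad5\sigma_j\ell_j\le15\Delta/\kappa\le1/\lambda\quad(j>k).
\end{equation}

A word is \textbf{$k$-good} if it is reduced. A word is \textbf{$j$-bad} if it is $j$-good, has length $3\ell_j$, and all its vertices in $X_j$ lie in $Y^{+2M_j}$ for some $(H,Y)\in\cQ_j$. A word is \textbf{$(j+1)$-good} if it is $j$-good and has no $j$-bad subword. Subwords of $j$-good words are $j$-good.

\begin{lem}\label{words}
For every $j\ge k$ the following hold.
\begin{enumerate}[{\normalfont (i)}]
\item The vertices in $X_j$ of a $j$-good word satisfy, for $a\le i\le b$,
\[
\kappa_j\sigma_j(b-a)\le d_j(x_a,x_b)\le\sigma_j(b-a),\qquad(x_a|x_b)_{x_i}\le M_j .
\]
\item Distinct $j$-good words of the same type and length are distinct in $G_j$.
\item There are at most $3nN^{2\ell_j}$ words of each type which are $j$-bad.
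\end{enumerate}
\end{lem}

\begin{proof}
For $j=k$, part (i) follows from (H2). If $w\ne w'$ are as in (ii), then $w^{-1}w'$ becomes a non-empty reduced word after the common prefix is cancelled. So (ii) also holds for $j=k$.

Assume (i) and (ii) at level $j$, and consider a $(j+1)$-good word. We claim that $\ov(x_a,x_b)\le5\sigma_j\ell_j$ for $a<b$. Otherwise, by (H3), there is an interval $I$ of length greater than $5\sigma_j\ell_j$ which parametrises a part of $[x_a,x_b]$ lying in some $Y^{+7\delta}$. As $i$ goes from $a$ to $b$, the numbers $(x_b|x_i)_{x_a}$ go from $0$ to $d_j(x_a,x_b)$ in steps of size at most $\sigma_j$. So $3\ell_j+1$ consecutive ones lie in $I$. By (H1) the corresponding vertices are within $M_j+11\delta\le2M_j$ of $Y$. They give a $j$-bad subword, and the claim is proved.

We can now use \eqref{sizes} and Lemma \ref{geod}. If $j>k$, all distances between vertices are multiplied by exactly $\lambda$, so (i) passes to level $j+1$. If $j=k$, then $x_i$ is within $t\le\theta_0/\lambda$ of $[x_a,x_b]$ by (H1) and (H2). In this case (i) at level $k+1$ follows from Lemma \ref{geod}(i) and the definitions of $\kappa$ and $M$. If two $(j+1)$-good words $w,w'$ agree in $G_{j+1}$, then $wo=w'o$ in $X_j$ by Lemma \ref{geod}(ii). By \eqref{inj} they agree in $G_j$. This completes the induction for (i) and (ii).

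For (iii), write a $j$-bad word as $w_1w_2w_3$, with blocks of length $\ell_j$, and let $Y$ be as in the definition. The ends of each block are at least $\Delta+10M_j$ apart. By (Q1) and (H3), $w_1$ determines $Y$, and $w_3$ determines $Y'=(w_1w_2)^{-1}Y$. So, given $w_1$ and $w_3$, two possible values of $w_2$ differ by an element of $\Stab(Y')$ of length at most $2\sigma_j\ell_j<T$. By (Q2), (Q3) and (N) there are at most $3n$ such elements. By (ii), each value comes from at most one word.
\end{proof}

\subsection{Random labellings}

A function $\chi\colon S\to\{\pm1\}$ is \textbf{balanced} if its sum is zero.

\begin{prop}\label{force}
For every $N\ge3^{20T}$ there is $m_0(N)$ with the following property. Suppose that a tower is given up to level $m\ge k+m_0(N)$, that $S\subset G_k$ is $k$-separated with $|S|=N$, and that $\chi$ is balanced. Then there is a relator family $\cQ_m$ such that every unitary representation $\pi$ of the quotient group satisfies
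\begin{equation}\label{forced}
\Big\|\frac1N\sum_{s\in S}\chi(s)\pi(s)\Big\|\le CN^{-\eps}.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $m>k$ and $\sigma:=\sigma_m\le1$. Put
\[
D=\lfloor N^{1/20T}\rfloor,\qquad\ell=\Big\lceil\frac{A+700M}{\kappa\sigma}\Big\rceil,\qquad\ell'=\Big\lceil\frac{A+14r_0}{\kappa\sigma}\Big\rceil,\qquad\mathsf g=\Big\lceil\frac T{\kappa\sigma}\Big\rceil .
\]
Then $\sigma\ell\le\Lambda$, $\sigma\ell'\le\Lambda'$, $\ell\le\ell'$ and $\mathsf g\le T\ell$. By the theorem of Erd\H os and Sachs \cite{ES}, followed by passing to the bipartite double cover, there is a $D$-regular bipartite graph $(\mathsf V,\mathsf E)$ of girth at least $\mathsf g$ with
\[
|\mathsf V|\le D^{2\mathsf g}\le N^{\ell/10}.
\]
As $m-k\to\infty$, both $\ell$ and $|\mathsf V|$ tend to infinity. All the estimates below are uniform in the tower and in $S$.

Orient each edge $e$ from its end $e^-$ in the first vertex class to its end $e^+$ in the second. Label the edges by independent uniformly distributed elements $s_e\in S$. An edge traversed backwards reads $s_e^{-1}$, so every path reads a word. Paths are always oriented and non-backtracking. Those counted in Steps 1 and 2 have length less than $T/2\sigma\le\mathsf g/2$. They are therefore simple and determined by their endpoints.

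\emph{Step 1: deleting edges.} Delete the edges of every path of length $2$ with non-reduced label, and of every path with a $j$-bad label, $k\le j<m$. All paths in the remaining graph $\Theta$ have $m$-good labels. By Lemma \ref{words}(iii), the expected number of deleted edges is at most
\[
2|\mathsf V|D^2/N+\sum_{j=k}^{m-1}3\ell_j\,|\mathsf V|D^{3\ell_j}\cdot3nN^{-\ell_j}\le C|\mathsf V|D^3/N .
\]
Here we used that $\ell_j$ is strictly increasing for $j>k$. So with probability at least $1/2$, at most $C|\mathsf E|/D$ edges are deleted.

\emph{Step 2: excluding coincidences.} We show that the probability of each of the following events tends to $0$.
\begin{enumerate}
\item[(I)] There is a path $\mathsf p$ with $m$-good label $w_1w_2w_3$, where the blocks have length $\ell$. There are also paths $\mathsf q_1,\mathsf q_2,\mathsf q_3$ disjoint from $\mathsf p$, with a common origin, lengths at most $4\ell/\kappa$ and labels $y_1,y_2,y_3$. Finally, some $g\in G_m$ satisfies $d_m(w_1\cdots w_ao,gy_ao)\le25M$ for $a=0,1,2,3$, where $y_0=1$.
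\item[(II)] There is a path with $m$-good label $w_1w_2w_3$, where the blocks have length $\ell'$, and some $u\ne1$ in $G_m$ moves all vertices of this word by at most $r_0$.
\end{enumerate}

For (I), fix the four paths and condition on all labels outside the middle third of $\mathsf p$. We may assume that $w_1$ and $w_3$ are $m$-good, so their lengths in $X_m$ are at least $A+14\cdot50M$. By (N), the conditions for $a=0,1$ leave at most $3n$ values of $g$. The conditions for $a=2,3$ leave at most $3n$ values of $(w_1w_2)^{-1}g$. So at most $9n^2$ values of $w_2$ are possible. By Lemma \ref{words}(ii), the probability of (I) is at most $9n^2|\mathsf V|^6N^{-\ell}$, which tends to $0$.

For (II), fix the path and condition on $w_1$ and $w_3$. By (A2), $w_1$ determines $E(u)$, and $w_3$ determines $E'=(w_1w_2)^{-1}E(u)w_1w_2$. By Lemma \ref{csa}, two possible values of $w_2$ differ by an element of $E'$, of length at most $2\Lambda'\le T$. By (N) and Lemma \ref{words}(ii), the probability of (II) is at most $3n|\mathsf V|^2N^{-\ell'}$, which tends to $0$.

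\emph{Step 3: choosing the labelling.} The signs $\chi(s_e)$ are independent and symmetric, and $|\mathsf E|=D|\mathsf V|/2$. By Hoeffding's inequality, with probability at least $1-2^{|\mathsf V|+1}\exp(-|\mathsf V|)$ we have
\begin{equation}\label{cut}
\Big|\sum_{e\in\mathsf E}\chi(s_e)\,\omega(e^-)\,\omega(e^+)\Big|\le2|\mathsf E|/\sqrt D\qquad\text{for all }\omega\colon\mathsf V\to\{\pm1\}.
\end{equation}
With probability tending to $1$, the empirical distribution of the labels is within $1/D$ of the uniform one in $\ell^1(S)$. For $m-k$ large we can therefore fix a labelling with these two properties, with at most $C|\mathsf E|/D$ deleted edges, and for which (I) and (II) fail.

\emph{Step 4: the relator family.} Let $\cT$ be the universal cover of a component of $\Theta$ which is not a tree. For a vertex $v$ of $\cT$, let $\alpha(v)\in G_m$ be the label of the path from a fixed root to $v$. By Lemma \ref{words}(i),
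\begin{equation}\label{tree}
\kappa\sigma\,d_{\cT}(v,v')\le d_m(\alpha(v)o,\alpha(v')o)\le\sigma\,d_{\cT}(v,v').
\end{equation}
So the group of deck transformations embeds as a free subgroup $H\le G_m$, with $\alpha(hv)=h\alpha(v)$. Its non-trivial elements satisfy $\tau\ge\kappa\sigma\mathsf g\ge T$. By Lemma \ref{words}(i) and (H1), the set $Z=\alpha(\cT)o$ is $2M$-quasi-convex. Thus $Y=Z^{+3M}$ is strongly quasi-convex, and $H$ acts on it cocompactly. Let $\cQ_m$ consist of the $G_m$-translates of all these couples $(H,Y)$.

Suppose that $\diam(Y^{+5\delta}\cap gY'^{+5\delta})>\Delta$, where $Y$ and $Y'$ come from $\cT$ and $\cT'$. We shall show that $\cT=\cT'$ and $g\in H$. This gives (Q1) and $\Stab(Y)=H$, so that $\cQ_m$ is a relator family.

There is a path $v_0,\dots,v_L$ in $\cT$, with images $x_i=\alpha(v_i)o$, such that $d_m(x_0,x_L)\ge\Delta-8M$ and $x_0,x_L$ lie within $8M$ of $gZ'$. Then $L\ge3\ell+3\ell'$. Since $(x_0|x_L)_{x_i}\le M$ and $Z'$ is $2M$-quasi-convex, each $x_i$ is within $25M$ of $g\alpha(v_i')o$ for some vertex $v_i'$ of $\cT'$.

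Fix $0\le i\le3\ell'$. By \eqref{tree}, the three paths from $v_i'$ to $v'_{i+\ell}$, $v'_{i+2\ell}$ and $v'_{i+3\ell}$ have length at most $(3\sigma\ell+50M)/\kappa\sigma\le4\ell/\kappa$. Since (I) fails, the projection to $\Theta$ of one of them meets the projection of $[v_i,v_{i+3\ell}]$. Hence $\cT=\cT'$, and $d_{\cT}(h_iv_i,v_i')\le7\ell/\kappa$ for some $h_i\in H$. It follows that $d_m(x_i,gh_ix_i)\le r_0$.

For $i<3\ell'$ we now get $d_m(h_ix_i,h_{i+1}x_i)\le2r_0+2\sigma<T$, so $h_i=h_{i+1}$. Thus $gh_0$ moves each of $x_0,\dots,x_{3\ell'}$ by at most $r_0$. Since (II) fails, $gh_0=1$.

\emph{Step 5: the inequality.} In the quotient group all closed paths of $\Theta$ have trivial labels. So there is a map $\bar\alpha$ from $\mathsf V$ to the quotient such that $s_e=\bar\alpha(e^-)^{-1}\bar\alpha(e^+)$ for every edge of $\Theta$. Let $\xi,\xi'$ be unit vectors. By \eqref{cut} and Grothendieck's inequality, whose real constant is less than $2$ \cite{Pi},
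\[
\Big|\sum_{e\in\mathsf E}\chi(s_e)\big\langle\pi(\bar\alpha(e^+))\xi,\pi(\bar\alpha(e^-))\xi'\big\rangle\Big|\le4|\mathsf E|/\sqrt D .
\]
For each edge of $\Theta$ the inner product equals $\langle\pi(s_e)\xi,\xi'\rangle$. Allowing for the deleted edges and for the empirical distribution of the labels, we bound the left side of \eqref{forced} by $4/\sqrt D+C/D$.
\end{proof}

\subsection{The limit group}

Enumerate the triples $(k,S,\chi)$, where $k\ge0$, the set $S\subset G_0$ is finite with $|S|\ge3^{20T}$, and $\chi$ is balanced on $S$. We build an infinite tower by treating these triples in turn. For each triple we first perform periodic steps, at least one, until the level is at least $k+m_0(|S|)$. Then, if $S$ maps injectively onto a $k$-separated subset of $G_k$, we perform the step given by Proposition \ref{force}. Let $G$ be the direct limit of the groups $G_j$.

\begin{cor}\label{limit}
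The group $G$ is infinite, has exponent $n$, and its finite subgroups are cyclic. Inequality \eqref{forced} holds for all $k$, all non-empty $k$-separated sets, all balanced functions and all unitary representations of $G$.
\end{cor}

\begin{proof}
Every element has $|g|_j\le1$ for large $j$, so $g^n=1$ after the next periodic step. A finite subgroup of $G$ is finitely presented, so it lifts to some $G_j$ and is cyclic. The commutator which survives in all $G_j$ shows that $G$ is not cyclic, hence not finite. The last statement holds by construction, after enlarging $C$ to cover $N<3^{20T}$.
\end{proof}

\section{Decay of coefficients}\label{dec}

It remains to deduce \eqref{decay} from Corollary \ref{limit}. In this section a \textbf{measure} is a non-negative element of the group algebra of total mass at most $1$, and $\mu_S$ is the uniform probability measure on $S$. For an element $\nu$ of the group algebra of $G$ or of some $G_k$, put
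\[
\|\nu\|_0=\sup\{\|\pi(\nu)\|:\pi\text{ a unitary representation of $G$ without non-zero invariant vectors}\}.
\]
This seminorm is invariant under left and right translations.

We shall prove bounds $C\beta^\eps$ for measures which give mass at most $\beta$ to certain sets. It is always enough to treat probability measures. Indeed, a measure of mass at most $\sqrt\beta$ satisfies the bound trivially, and normalising any other measure replaces $\beta$ by at most $\sqrt\beta$.

\subsection{Two measures separated by a long element}

\begin{lem}\label{sandwich}
Let $h\in G_k$ and $t=|h|_k\in[R,\theta_0/\lambda]$. Let $\nu,\nu'$ be measures on $\{g\in G_k:|g|_k\le10^{-4}t\}$ whose atoms have mass at most $\beta$. Then $\|\nu h\nu'\|_0\le C\beta^\eps$.
\end{lem}

\begin{proof}
Assume that $\nu,\nu'$ are probability measures and $\beta\le1$. Let $g_0$ be one of the generators, and let $N$ be the least even integer with $N\ge\beta^{-1/3}$. Choose independent elements $a_i,b_i$ for $1\le i\le N$. Each $b_i$ has law $\nu'$, while $a_i$ has law $\nu$ for $i\le N/2$ and law $g_0\nu$ for $i>N/2$. All these elements have length at most $\eta t$, where $\eta=2\cdot10^{-4}$. Put $s_i=a_ihb_i$, so that $t/2\le|s_i|_k\le2t$.

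Suppose that $i\neq j$ and $(s_io|s_jo)_o>t/10$. Put $u=a_i^{-1}a_j$. Then $|u|_k\le2\eta t$ and $(ho|uho)_o\ge t/10-3\eta t\ge t/11$. Let $z\in[o,ho]$ be at distance $t/11$ from $o$. Comparing $[o,ho]$ and $[uo,uho]$ with $[o,uho]$ by (H1), we get
\[
d_k(z,uz)\le2\eta t+8\delta\le t/500 .
\]
Since $t/11\ge A+14t/500$, the bound (N) places $u$ in a set of at most $3n$ elements which depends only on $h$. So this event has probability at most $3n\beta$. The same argument applies to $s_i^{-1}$ and $s_j^{-1}$.

Hence, with probability at least $1-3nN^2\beta$, the elements $s_i$ are distinct and form a $k$-separated set. Apply \eqref{forced}, with sign $+1$ for $i\le N/2$ and $-1$ otherwise, and take expectations. This gives
\[
\tfrac12\|(1-g_0)\nu h\nu'\|_0\le CN^{-\eps}+3nN^2\beta .
\]
By property (T), every vector $\xi$ in a representation of $G_0$ without non-zero invariant vectors satisfies $\|\xi\|\le C\max_{g_0}\|\xi-\pi(g_0)\xi\|$. The lemma follows.
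\end{proof}

Let $\cB_k$ be the image in $G$ of $\{g\in G_k:|g|_k\le4R\}$. These sets are finite and symmetric, they increase with $k$, and they cover $G$. By \eqref{lift},
\begin{equation}\label{down}
\text{every element of $\cB_{k+1}$ has a lift $g\in G_k$ with $|g|_k\le F(4R)/\lambda$.}
\end{equation}
A \textbf{translate} of $\cB_k$ will mean a set $u\cB_kv$ with $u,v\in G$.

\begin{cor}\label{far}
If $\nu,\nu'$ are measures on $\cB_k$ with atoms of mass at most $\beta$, and $h\in G\setminus\cB_{k+1}$, then $\|\nu h\nu'\|_0\le C\beta^\eps$.
\end{cor}

\begin{proof}
Choose $j>k$ with $h\in\cB_{j+1}\setminus\cB_j$. By \eqref{down}, $h$ has a lift to $G_j$ of length between $4R$ and $F(4R)/\lambda$. The elements of $\cB_k$ have lifts of length at most $4R\lambda\le10^{-4}\cdot4R$. Apply Lemma \ref{sandwich} at level $j$.
\end{proof}

\subsection{Measures spread at one scale}

\begin{lem}\label{near}
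If a measure $\nu$ on a translate of $\cB_{k+2}$ gives mass at most $\beta$ to every translate of $\cB_k$, then $\|\nu\|_0\le C\beta^\eps$.
\end{lem}

\begin{proof}
For two families of sets write $\mathcal F\prec\mathcal F'$ if $\|\nu\|_0\le C\beta^\eps$ whenever $\nu$ is carried by a member of $\mathcal F'$ and gives mass at most $\beta$ to all members of $\mathcal F$.

This relation is transitive, at the cost of halving $\eps$ and doubling $C$. Indeed, let $\mathcal F\prec\mathcal F'\prec\mathcal F''$, and let $\nu$ be carried by a member of $\mathcal F''$. Remove from $\nu$, one after another, restrictions to members of $\mathcal F'$ which have mass at least $\sqrt\beta$. After normalisation each removed piece gives mass at most $\sqrt\beta$ to the members of $\mathcal F$. So these pieces contribute at most $C\beta^{\eps/2}$ in total. The remainder gives mass less than $\sqrt\beta$ to the members of $\mathcal F'$, so it satisfies the same bound.

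Let $\mathcal C(t)$ be the family of sets $\{g\in G_k:d_k(x,gy)\le t\}$, where $x,y\in X_k$. If $g,g'$ belong to such a set, then $g'g^{-1}$ moves $x$, and $g^{-1}g'$ moves $y$, by at most $2t$. So by (A3), if the set has more than $n$ elements, then $x$ and $y$ lie within $t+1$ of $G_ko$. We claim that
\begin{equation}\label{onestep}
\mathcal C(t)\prec\mathcal C(t+1)\qquad\text{for }R\le t\le F(4R)/\lambda .
\end{equation}

Let $\nu$ be a probability measure on $\{g:d_k(x,gy)\le t+1\}$ which gives mass at most $\beta$ to the members of $\mathcal C(t)$. Its atoms have mass at most $\beta$, so we may assume that it has more than $n$ of them. After translating $\nu$, we may assume that $x$ and $y$ lie within $t+2$ of $o$. Then $\nu$ is carried by elements of length at most $4t$.

For every $z\in X_k$ we have $\nu\{g:(gy|z)_x>5\delta\}\le\beta$. Indeed, let $x'\in[x,z]$ be at distance $5\delta$ from $x$. By (H1), the elements in question satisfy $d_k(x',gy)\le t+1-\delta\le t$. Likewise $\nu\{g:(g^{-1}x|z)_y>5\delta\}\le\beta$.

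Let $L=10^5+1$, let $g_1,\dots,g_L$ be independent with law $\nu$, and put $h=g_1^{-1}g_2g_3^{-1}\cdots g_L^{-1}$. Consider the chain
\[
y,\quad g_1^{-1}x,\quad g_1^{-1}g_2y,\quad\dots,\quad hx .
\]
With probability at least $1-2L\beta$, all its steps have length in $(t,t+1]$ and all Gromov products at its corners are at most $5\delta$. In that case (H2) gives $4\cdot10^4t\le|h|_k\le10^6t\le\theta_0/\lambda$. By Lemma \ref{sandwich},
\[
\|\nu\|_0^{L+2}=\|\nu(\nu^*\nu)^{(L+1)/2}\|_0\le\mathbb E\,\|\nu h\nu\|_0\le C\beta^\eps+2L\beta .
\]
This proves \eqref{onestep}. Using transitivity an absolutely bounded number of times, we obtain $\mathcal C(R)\prec\mathcal C(F(4R)/\lambda)$.

Now let $\nu$ be a measure on $\cB_{k+1}$ which gives mass at most $\beta$ to the translates of $\cB_k$. By \eqref{down} it lifts to a member of $\mathcal C(F(4R)/\lambda)$. Each member of $\mathcal C(R)$ either has at most $n$ elements or, since $3R+2\le4R$, maps into a translate of $\cB_k$. So the lift gives it mass at most $n\beta$. Therefore the relation $\prec$ holds between the translates of $\cB_k$ and those of $\cB_{k+1}$, uniformly in $k$. One more use of transitivity finishes the proof.
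\end{proof}

\subsection{Arbitrary finite sets}

\begin{thm}\label{final}
The group $G$ satisfies \eqref{decay} with an absolute $\eps>0$.
\end{thm}

\begin{proof}
Suppose first that $|S|=Jq^2$, where $q>|\cB_0|$. Partition $S$ into subsets of size $q$ by the following rule. At each stage take $q$ of the remaining elements which lie in a translate of $\cB_k$, with $k$ as small as possible. The successive values of $k$ are positive and non-decreasing. Let $S_1$ be the union of the first $q$ subsets, $S_2$ the union of the next $q$ subsets, and so on up to $S_J$.

We claim that
\begin{equation}\label{triple}
\|\mu_{S_i}\mu_{S_j}^*\mu_{S_l}\|_0\le Cq^{-\eps}\qquad\text{for }i,l<j .
\end{equation}
Let $k$ be the value attached to the last subset of $S_{j-1}$. By its minimality, $S_j$ has fewer than $q$ elements in each translate of $\cB_{k-1}$. The measures $\mu_{S_i}$ and $\mu_{S_l}$ are averages of translates of uniform measures on $q$-element subsets of $\cB_k$. So it is enough to estimate $\nu v\mu_{S_j}^*u\nu'$, where $\nu,\nu'$ are two such uniform measures and $u,v\in G$.

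Split $\mu_{S_j}$ into its restriction to $u\cB_{k+1}v$ and the rest. The restriction gives mass at most $1/q$ to each translate of $\cB_{k-1}$, so its norm is at most $Cq^{-\eps}$ by Lemma \ref{near}. Every other $s\in S_j$ has $vs^{-1}u\notin\cB_{k+1}$, so $\|\nu vs^{-1}u\nu'\|_0\le Cq^{-\eps}$ by Corollary \ref{far}. This proves \eqref{triple}.

With $\eps$ as in \eqref{triple}, take $J=\lfloor q^{\eps/5}\rfloor$. Lemma \ref{hilb} gives
\[
\|\mu_S\|_0\le3J^{-1/2}+CJ^4q^{-\eps}\le Cq^{-\eps/10}.
\]
For an arbitrary large set $S$ put $q=\lfloor|S|^{1/3}\rfloor$, and write $\mu_S$ as the average of $\mu_{S'}$ over all $S'\subset S$ with $Jq^2$ elements. Sets of bounded size are covered by enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ has property (T), being a quotient of $G_0$. Combine Corollary \ref{limit}, Theorem \ref{final} and Proposition \ref{crit}.
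\end{proof}

\section{Concluding remarks and open problems}

\begin{enumerate}
\item The Abelian subgroups of a group do not decide whether the Wiener--Pitt phenomenon occurs. For large odd $n$, the Abelian subgroups of the free Burnside group of rank $2$ and exponent $n$ are finite cyclic \cite{Ad}, as they are in our group. However, it contains a free Burnside group of infinite rank \cite{Sh}, so it exhibits the phenomenon by Proposition \ref{pos}. We do not have a characterisation of the groups for which the phenomenon occurs, and we do not know whether it occurs for some Tarski monster.

\item Other conclusions of \cite{OW} also fail for the groups of Theorem \ref{main}. The space $\triangle(\B(G))$ is countable, whereas it is non-separable in the presence of an infinite Abelian subgroup. The set $\NS(G)$ is closed under addition. A fixed power of every element of $\B_0(G)$ lies in $\mathrm A(G)$, in contrast with the Abelian case discussed in \cite[Section 7, item (4)]{OW}.

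\item Our groups have the Howe--Moore property, so all their ergodic probability measure preserving actions are mixing. Since every element of $\B(G)$ has a limit at infinity, there is no infinite subset of $G$ on which $\B(G)$ interpolates all bounded functions. Applied to the regular representation, Theorem \ref{main}(i) gives an inclusion of Kunze--Stein type, $\ell^{p'}(G)*\ell^2(G)\subset\ell^2(G)$, where $p'=p/(p-1)>1$.

\item The value of $p$ given by the proof is enormous. Is there an infinite discrete group for which Theorem \ref{main}(i) holds with every $p>2$?
\end{enumerate}

\end{document}
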